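\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title{A Non-uniqueness Theorem for Tangent Maps into Complete Analytic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
A tangent map is what one sees on magnifying a harmonic map indefinitely about a point. For energy minimizing maps into real-analytic manifolds, Simon proved that a tangent map which is smooth away from the origin does not depend on the sequence of magnifications. We show that for complete targets the smoothness hypothesis cannot be removed. We construct an energy minimizing map from $\R^{21}$ into a complete real-analytic manifold of bounded geometry which has a whole circle of tangent maps at one point. The target is not compact, and the problem for closed analytic targets remains open.

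\section{Introduction}
Singular points of harmonic maps, like those of minimal submanifolds, are studied by magnification. Let $u$ be an energy minimizing map from a neighbourhood of $0\in\R^n$ into a Riemannian manifold $N$. A \emph{tangent map} of $u$ at $0$ is a limit in $W^{1,2}_\loc$ of the maps $x\mapsto u(\rho_mx)$ for some sequence $\rho_m\to0$. Schoen and Uhlenbeck \cite{SU} proved that for compact $N$ tangent maps exist and are constant along rays.

The present paper concerns the \emph{uniqueness} problem: can two sequences $\rho_m$ give different tangent maps?

Simon \cite{Simon} proved that they cannot if $N$ is real analytic and one tangent map is smooth on $\R^n\setminus\{0\}$. White \cite{White} showed that they can if $N$ is merely $C^\infty$. A recent summary is given in \cite[Remark~1.13]{GL}. This leaves the case of an analytic target and a tangent map whose singularity is not isolated. The rectifiability theorems of Simon \cite{Simon2} and of Naber and Valtorta \cite{NV} apply to such singularities, but they describe almost every singular point rather than a given one. As far as we know, no minimizing map into a complete analytic manifold has been shown to have two tangent maps at a point.

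It is useful to see why White's method needs a non-analytic metric. It may be divided into three steps:
\begin{itemize}
\item[(i)] One takes for $N$ a warped product with a round sphere as fibre. A map of the form $\bigl(p(|x|),x/|x|\bigr)$ is harmonic when $p$, as a function of $t=-\log|x|$, moves like a particle with friction. The potential is the warping function.
\item[(ii)] The slowly moving solutions approximately follow the gradient flow of the potential.
\item[(iii)] One chooses a potential with a valley which spirals towards a circle of critical points. Each point of the circle then gives a tangent map.
\end{itemize}
Step (iii) is impossible for an analytic potential, by the inequality of \L{}ojasiewicz. Simon's theorem rests on an extension of that inequality to the energy of maps $S^{n-1}\to N$ near a smooth harmonic map. This extension involves the metric only near the image of that map, so it holds whether or not $N$ is compact.

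We shall show that near a \emph{singular} harmonic map $S^{n-1}\to N$ the energy can have a spiral valley even though $N$ is analytic. Write the points of $\R^n$, $n\ge21$, as $x=(x_1,x_2,x_3,x')$ with $x_1,x_2,x_3\in\R^7$.

\begin{thm}\label{main}
There is a complete real-analytic metric on
\[N=\R^6\times S^1\times S^6\times S^6\times S^6\]
with the following property. For every $n\ge21$ there is an energy minimizing map $u:\R^n\to N$ whose tangent maps at $0$ are exactly the maps
\begin{equation}\label{phi}
\varphi_z(x)=\Bigl(0,\,z,\,\frac{x_1}{|x_1|},\,\frac{x_2}{|x_2|},\,\frac{x_3}{|x_3|}\Bigr),\qquad z\in S^1.
\end{equation}
\end{thm}

\begin{rem}
The metric is given by an explicit formula. Its coefficients extend holomorphically to a complex tube of fixed width, and on the whole tube they may be taken arbitrarily close to those of the standard product metric. In particular the injectivity radius is positive, and the curvature and each of its derivatives are bounded.
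\end{rem}

\begin{rem}
The magnified maps subconverge strongly in $W^{1,2}_\loc$, so no energy concentrates. All the tangent maps take values in one compact subset of $N$. Theorem~\ref{refined} below also gives the speed at which the circle is traversed: at radius $\rho$ the angle $z$ is a constant multiple of $\log\log(1/\rho)$, up to a bounded error.
\end{rem}

\begin{rem}
The uniqueness problem is most often posed for closed $N$, and we do not settle that case. The $\R^6$-component of our map tends to $0$ under magnification but is unbounded near the singular set, and the proof uses this in an essential way. The theorem does show that a proof of uniqueness for closed targets cannot rest only on uniform local bounds for the geometry and the analyticity of $N$.
\end{rem}

Here is the idea of the proof. We keep White's warped products but use three sphere factors. We first choose the warping functions so that the equation for homogeneous maps follows from a first-order equation, by the device of Bogomol'nyi \cite{Bog}. This gives an explicit family $q_{T,z}$ of homogeneous solutions. Its components $h_{ij}$ are small until $\log(|x_j|/|x_i|)$, measured in a suitable unit, reaches $T$, and they grow slowly afterwards.

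Consider the thin region $|x_1|\ll|x_2|\ll|x_3|$ in which $h_{12}$ and $h_{23}$ are both of order one. Logarithms add, so in that region the value of $h_{13}$ determines $T$ up to a bounded error. An analytic perturbation of the metric can therefore detect $T$. We choose one which changes the energy of $q_{T,z}$ by approximately a multiple of
\[e^{-\kappa T}\bigl(\alpha-\cos(T-z)\bigr),\qquad\alpha>1.\]
In the coordinates $(e^{-T},z)$ this function has a spiral valley. It remains to find a harmonic map which follows the valley. Slow solutions governed by a reduced gradient flow go back to Adams and Simon \cite{AS}. We obtain ours by the fixed-point construction of centre manifolds \cite{Kir,VI}. Minimality comes from Hardy's inequality, as in the work of J\"ager and Kaul \cite{JK} on the equator map.

The sections are arranged in the following order:
\begin{itemize}
\item In \S\ref{statement} we define the metric and give a more precise form of Theorem~\ref{main}.
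\item In \S\ref{minimality} we show that every solution of a certain semilinear system with rotational symmetry gives a minimizing map.
\item In \S\ref{homogeneous} we construct the family $q_{T,z}$ and compute its perturbed energy.
\item In \S\ref{cylinder} we solve the system and estimate how $T$ and $z$ change from one scale to the next.
\item In \S\ref{completion} we show that the solution stays in the valley, which finishes the proof.
\end{itemize}

\section{Statement of Main Result}\label{statement}
Let $P=\R^6\times(\R/2\pi\Z)$ with its flat metric $g_P$. We write its points as $p=(h,z)$. The six components $h_{ij}$ of $h$ are indexed by the ordered pairs of distinct elements of $\{1,2,3\}$. Functions on $P$ are identified with functions on $\R^6\times\R$ which are $2\pi$-periodic in $z$.

Let $g_i$ be the unit round metric on the $i$-th sphere factor of $N=P\times(S^6)^3$. Our metric has the form
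\begin{equation}\label{metric}
g=g_P+\sum_{i=1}^3\Bigl(1+\frac{W_i}{3}\Bigr)g_i,
\end{equation}
where $W_1,W_2,W_3$ are small functions on $P$. Sobolev maps into $N$ are defined through the standard embedding $N\subset\R^6\times\R^2\times\R^{21}$. The energy of $u=(p,v_1,v_2,v_3)$ on a ball $B$ is
\[
E(u;B)=\frac12\int_B\Bigl(|\nabla p|^2+\sum_i\Bigl(1+\frac{W_i(p)}3\Bigr)|\nabla v_i|^2\Bigr)dx.
\]
We call $u\in W^{1,2}_\loc(\R^n;N)$ \emph{energy minimizing} if $E(u;B)\le E(\tilde u;B)$ for every ball $B$ and every $\tilde u\in W^{1,2}_\loc(\R^n;N)$ which equals $u$ outside $B$.

We now define the functions $W_i$. For $s\in\R$ put
\[
Z(s)=s^2+\frac{s^4}4,\qquad Y(s)=se^{Z(s)},\qquad Q=\frac{Y}{1+Y^2},\qquad \Lambda=\frac12\log(1+Y^2).
\]
Let $\nu$ be a positive integer, and put
\[
L=17\nu+5,\qquad \kappa_1=L+5\nu,\qquad \kappa_2=L+12\nu,\qquad \kappa=L+17\nu=2L-5.
\]
For complex $\lambda$ with $|\mathrm{Re}\,\lambda|<\kappa$, Euler's beta integral gives
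\[
I(\lambda):=\int_\R\frac{e^{-\lambda y}\,dy}{(2\cosh y)^{\kappa}}
=\frac{\Gamma\bigl(\frac{\kappa+\lambda}2\bigr)\Gamma\bigl(\frac{\kappa-\lambda}2\bigr)}{2\Gamma(\kappa)}\ne0.
\]
We may thus choose $b>0$ and $\beta,A\in\R$ so that
\begin{equation}\label{constants}
\begin{split}
I(\kappa_1-\sqrt{-1})\,I(\kappa_2-\sqrt{-1})&=b\,e^{\sqrt{-1}\beta},\\
A\,I(\kappa_1)\,I(\kappa_2)&=b\Bigl(1+\frac1{4\kappa^2}\Bigr).
\end{split}
\end{equation}
Let $\Phi(s)=-1/\bigl(2\nu(1+s^2)\bigr)$, and define
\begin{equation}\label{U}
U_i=\sum_{j\ne i}\Bigl(\tfrac12\Phi'(h_{ij})^2+\tfrac12\Phi'(h_{ji})^2-5\Phi(h_{ij})+5\Phi(h_{ji})\Bigr).
\end{equation}
For $\{i,j,k\}=\{1,2,3\}$ define
\begin{equation}\label{V}
V_{ijk}=Q(h_{ij})^\kappa\,Q(h_{jk})^\kappa\,e^{-L\Lambda(h_{ik})}
\Bigl(A-\cos\bigl(\Lambda(h_{ik})-z-\beta\bigr)\Bigr)
\end{equation}
and $V_i=V_{ijk}+V_{ikj}$. Finally, for $\epsilon>0$, put
\[W_i=U_i+\epsilon V_i.\]

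\begin{prop}\label{analytic}
There is $\varrho>0$, independent of $\nu$, such that $U_i$ and $V_i$ extend to bounded holomorphic functions on the tube where all coordinates have imaginary part less than $\varrho$ in absolute value. On this tube $\sup|U_i|=O(1/\nu)$. On the real line $Q,Q',Q''$ are bounded, and $\Lambda',\Lambda''$ have polynomial growth.
\end{prop}
\begin{proof}
On the strip $|\mathrm{Im}\,s|\le1/2$ the functions $\nu\Phi$ and $\nu\Phi'$ are holomorphic, bounded and independent of $\nu$. This proves the claims about $U_i$.

On the same strip,
\[\mathrm{Re}\,Z=|s|^4/4+O(1+|s|^2),\qquad \mathrm{Im}\,Z=O(1+|s|^3).\]
So the real part of $s^2+e^{-2Z}$ tends to $+\infty$ at both ends of the strip. It is positive on the real axis. Hence it has a positive lower bound on a narrower strip $|\mathrm{Im}\,s|\le\varrho$. On that strip
\[
Q=\frac{se^{-Z}}{s^2+e^{-2Z}}\qquad\text{and}\qquad\Lambda=Z+\frac12\log\bigl(s^2+e^{-2Z}\bigr)
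\]
are holomorphic, $Q$ is bounded, and $\Lambda=Z+O(\log(2+|s|))$. The functions $e^{-L\Lambda}$ and $e^{(-L\pm\sqrt{-1})\Lambda}$ have modulus at most $\exp\bigl(-L|s|^4/4+O(1+|s|^3)\bigr)$, so they too are bounded. This proves the claim about $V_i$. The last assertion follows from Cauchy's estimates.
\end{proof}

In particular every derivative of $W_i$ is bounded on $P$. By taking first $\nu$ large and then $\epsilon$ small, we can make $W_i$ as small as we please on the tube. The metric \eqref{metric} is then complete and analytic, and the hypothesis of the next theorem holds.

\begin{thm}\label{refined}
There is an absolute constant $\delta\in(0,1/100]$ with the following property. Suppose that $\nu$ and $\epsilon>0$ are such that
\begin{equation}\label{small}
|W_i|\le\delta,\qquad|DW_i|\le\delta,\qquad|D^2W_i|\le\delta\qquad\text{on }P,\quad i=1,2,3.
\end{equation}
Then there are a map $u\in W^{1,2}_\loc(\R^{21};N)$ and real numbers $z_0<z_1<z_2<\cdots$ such that:
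\begin{itemize}
\item[\rm(a)] $u$ is energy minimizing for the metric \eqref{metric};
\item[\rm(b)] $z_{m+1}-z_m\to0$ and $z_m=\kappa^{-1}\log m+O(1)$ as $m\to\infty$;
\item[\rm(c)] for every ball $B\subset\R^{21}$,
\[\lim_{m\to\infty}\ \sup_{m\le t\le m+1}\bigl\|u(e^{-t}\,\cdot\,)-\varphi_{z_m}\bigr\|_{W^{1,2}(B)}=0.\]
\end{itemize}
\end{thm}

The value of $\delta$ is fixed in \S\ref{cylinder}. From now on $\nu$ and $\epsilon$ are fixed and satisfy \eqref{small}. The letter $C$ and the symbols $O$, $o$ may depend on $\nu$ and $\epsilon$ unless stated otherwise.

\section{A Minimality Criterion}\label{minimality}
In this section we reduce the problem to a semilinear system. On $\R^{21}=(\R^7)^3$ put $r_i=|x_i|$ and $\omega_i=x_i/r_i$. Then $|\nabla\omega_i|^2=6r_i^{-2}$, and $-\Delta\omega_i=6r_i^{-2}\omega_i$ weakly. The map $(p,\omega_1,\omega_2,\omega_3)$ has energy density
\[\frac12|\nabla p|^2+\sum_i\frac{3+W_i(p)}{r_i^2},\]
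and the corresponding Euler--Lagrange equation for $p$ is
\begin{equation}\label{system}
\Delta p=\sum_ir_i^{-2}\,\nabla W_i(p).
\end{equation}
Hardy's inequality in $\R^7$, integrated over the other variables, gives
\begin{equation}\label{hardy}
\int\frac{|\eta|^2}{r_i^2}\,dx\le\frac4{25}\int|\nabla\eta|^2\,dx
\end{equation}
for compactly supported $\eta\in W^{1,2}(\R^{21})$.

\begin{prop}\label{min}
Let $p\in W^{1,2}_\loc(\R^{21};\R^6\times\R)$ be a weak solution of \eqref{system} which is invariant under $O(7)^3$. Then $u=(p,\omega_1,\omega_2,\omega_3)$, regarded as a map into $N$, is energy minimizing.
\end{prop}
\begin{proof}
Let $\tilde u=(\tilde p,v_1,v_2,v_3)$ equal $u$ outside a ball $B$. Every $W^{1,2}$ map from a ball into the circle lifts to a real-valued $W^{1,2}$ function \cite{BZ}. Apply this on a larger ball to the circle component of $\tilde p-p$. Outside $B$ the lift takes values in $2\pi\Z$, so it is constant there, and we may take that constant to be $0$. Thus $\tilde p=p+\eta$, where $\eta\in W^{1,2}(\R^{21};\R^6\times\R)$ vanishes outside $B$.

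Put $f_i=1+W_i(p+\eta)/3$ and $\zeta_i=v_i-\omega_i$. Then
\[E(\tilde u;B)-E(u;B)=D_0+\tfrac12(D_1+D_2+D_3),\]
where
\begin{align*}
D_0&=\int\Bigl(\tfrac12|\nabla\eta|^2+\nabla p\cdot\nabla\eta+\sum_ir_i^{-2}\bigl(W_i(p+\eta)-W_i(p)\bigr)\Bigr),\\
D_i&=\int f_i\bigl(|\nabla\zeta_i|^2+2\nabla\omega_i\cdot\nabla\zeta_i\bigr),\qquad i=1,2,3.
\end{align*}
Testing \eqref{system} with $\eta$, and using Taylor's formula and \eqref{hardy}, we get
\[
D_0\ge\frac12\int|\nabla\eta|^2-\frac\delta2\sum_i\int\frac{|\eta|^2}{r_i^2}\ge\Bigl(\frac12-\frac{6\delta}{25}\Bigr)\int|\nabla\eta|^2.
\]

To estimate $D_i$, test the equation of $\omega_i$ with $f_i\zeta_i\in W^{1,2}\cap L^\infty$. Since $|v_i|=|\omega_i|=1$ we have $2\omega_i\cdot\zeta_i=-|\zeta_i|^2$, and so
\[
D_i=\int f_i\Bigl(|\nabla\zeta_i|^2-\frac{6|\zeta_i|^2}{r_i^2}\Bigr)-2\int\sum_{\gamma=1}^{21}\partial_\gamma f_i\,\partial_\gamma\omega_i\cdot\zeta_i.
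\]
We have $|f_i-1|\le1/300$. By \eqref{hardy} the first integral is at least
\[\Bigl(\frac{25}4\cdot\frac{299}{300}-6\cdot\frac{301}{300}\Bigr)\int\frac{|\zeta_i|^2}{r_i^2}\ge\frac15\int\frac{|\zeta_i|^2}{r_i^2}.\]
The gradient in $x_i$ of each component of $p$ is radial, so $\sum_\gamma\partial_\gamma p\otimes\partial_\gamma\omega_i=0$. By the chain rule it follows that
\[\Bigl|\sum_\gamma\partial_\gamma f_i\,\partial_\gamma\omega_i\Bigr|\le\frac{\delta\,|\nabla\eta|}{3r_i}.\]
Consequently
\[D_i\ge\Bigl(\frac15-\frac\delta3\Bigr)\int\frac{|\zeta_i|^2}{r_i^2}-\frac\delta3\int|\nabla\eta|^2.\]
Adding these estimates, we obtain
\[E(\tilde u;B)-E(u;B)\ge\frac14\int|\nabla\eta|^2+\frac1{20}\sum_i\int\frac{|\zeta_i|^2}{r_i^2}\ge0.\qedhere\]
\end{proof}

\section{Homogeneous Solutions}\label{homogeneous}
In this section we solve \eqref{system} explicitly with $U_i$ in place of $W_i$. We then evaluate the perturbation $V_i$ on the solutions.

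Let $S=S^{20}$, with its rotation-invariant probability measure $d\sigma$. A bar denotes the mean over $S$. On $S$ put $w=\sum_ir_i^{-2}$, which is integrable. Applying \eqref{hardy} to the product of a fixed radial cut-off and a function $f$ on $S$ gives
\begin{equation}\label{hardyS}
\int_Sw|f|^2d\sigma\le C_1^2\int_S\bigl(|f|^2+|\nabla_Sf|^2\bigr)d\sigma,
\end{equation}
with an absolute constant $C_1$.

The function $Y$ is an increasing bijection of $(0,\infty)$, and $Y'/Y=(1+s^2)^2/s$. Define $H:\R\to(0,\infty)$ by $Y(H(y))=e^y$. Then
\begin{equation}\label{H}
H'=\frac{H}{(1+H^2)^2},\qquad Q(H(y))=\frac1{2\cosh y},\qquad\Lambda(H(y))=\frac12\log(1+e^{2y}).
\end{equation}
Both $H'$ and $H''$ are bounded, and $0<H'\le H\le e^y$. For $y\le0$ we have $H\le1$, and hence $H'\ge e^{y-5/4}/4$.

Put $\xi_{ij}=\log(r_j/r_i)$. For $T,z\in\R$ define
\[
q_{T,z}=(h,z),\qquad h_{ij}=H\Bigl(\frac{\xi_{ij}}\nu-T\Bigr).
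\]
This map is constant along rays, and we also regard it as a map $S\to\R^6\times\R$. Put
\[J_T=\partial_Tq_{T,z},\qquad G(T)=\int_S|J_T|^2d\sigma,\qquad\mu(T)=\int_SH\Bigl(\frac{\xi_{12}}\nu-T\Bigr)d\sigma.\]
The last component of $J_T$ is zero, and $J_T$ and $\partial_TJ_T$ are bounded uniformly in $T$. By symmetry $\bar q_{T,z}=(\mu(T),\dots,\mu(T),z)$. Since $\mu$ is strictly decreasing, this mean determines $(T,z)$.

\begin{prop}\label{family}
The map $q=q_{T,z}$ belongs to $W^{1,2}(S)$ and is a weak solution of
\begin{equation}\label{link}
\Delta_Sq=\sum_ir_i^{-2}\,\nabla U_i(q).
\end{equation}
Each of the bounded fields $J=J_T$ and $J=\partial_zq$ belongs to $W^{1,2}(S)$ and is a weak solution of
\begin{equation}\label{jacobi}
\Delta_SJ=\sum_ir_i^{-2}\,D^2U_i(q)J.
\end{equation}
As $T\to\infty$ we have $q_{T,z}-(0,z)\to0$ in $W^{1,2}(S)$, uniformly in $z$.
\end{prop}
\begin{proof}
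Where $r_1r_2r_3\ne0$ we have, in $\R^{21}$,
\[|\nabla\xi_{ij}|^2=r_i^{-2}+r_j^{-2},\qquad\Delta\xi_{ij}=5\bigl(r_j^{-2}-r_i^{-2}\bigr).\]
By \eqref{H}, $dh_{ij}/d\xi_{ij}=\Phi'(h_{ij})$. Hence
\[
\Delta h_{ij}=\frac{(\Phi'\Phi''-5\Phi')(h_{ij})}{r_i^2}+\frac{(\Phi'\Phi''+5\Phi')(h_{ij})}{r_j^2}.
\]
By \eqref{U} this is the $h_{ij}$-component of \eqref{link}. The $z$-component is trivial. Differentiating in $T$ and $z$ gives \eqref{jacobi} on the same set.

The gradients of $q$ and $J$ are bounded by $C\sqrt w\in L^2(S)$. The right-hand sides of the two equations are bounded by $Cw\in L^1(S)$. The sets $\{r_i=0\}$ have codimension $7$, so they can be removed by cut-off functions whose gradients tend to $0$ in $L^2$. Thus both equations hold weakly on all of $S$. The last assertion follows by dominated convergence.
\end{proof}

\begin{lem}\label{sizes}
For $T\ge1$ and $a=e^{-T}$ we have
\begin{equation}\label{muG}
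-\mu'(T)\ge C^{-1}a,\qquad C^{-1}a^2\le G(T)\le Ca^2,\qquad|G'(T)|\le C,
\end{equation}
and
\begin{equation}\label{Vsmall}
|DV_i(q_{T,z})|+|D^2V_i(q_{T,z})|\le Ca^{L-1}\quad\text{almost everywhere on }S.
\end{equation}
\end{lem}
\begin{proof}
The lower bounds in \eqref{muG} follow by integrating over the set $\{|\xi_{12}|\le\nu\}$, on which $H'(\xi_{12}/\nu-T)\ge C^{-1}a$. The upper bound for $G$ follows from $H'(y)\le e^y$, because $(r_j/r_i)^{2/\nu}\le w$. The bound for $G'$ holds because $J_T$ and $\partial_TJ_T$ are bounded.

By Proposition~\ref{analytic}, the function $Q^\kappa$ and its first two derivatives are bounded by $C|Q|^{\kappa-2}\le C|Q|^{L-1}$. Every polynomial in $s$ is $O(e^{\Lambda(s)})$. So the function $e^{-L\Lambda}\bigl(A-\cos(\Lambda-z-\beta)\bigr)$ and its derivatives of order at most two are bounded by $Ce^{-(L-1)\Lambda}$.

Put $y_1=\xi_{ij}/\nu-T$ and $y_2=\xi_{jk}/\nu-T$. Since $\xi_{ik}=\xi_{ij}+\xi_{jk}$, we have
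\begin{equation}\label{add}
h_{ij}=H(y_1),\qquad h_{jk}=H(y_2),\qquad h_{ik}=H(T+y_1+y_2).
\end{equation}
By \eqref{H},
\[Q(h_{ij})\,Q(h_{jk})\,e^{-\Lambda(h_{ik})}\le e^{y_1}e^{y_2}e^{-(T+y_1+y_2)}=a.\]
This proves \eqref{Vsmall}.
\end{proof}

The perturbation adds $\epsilon F(T,z)$ to the mean energy density of $q_{T,z}$ on $S$, where
\[F(T,z)=\int_S\sum_ir_i^{-2}\,V_i(q_{T,z})\,d\sigma.\]
We shall need its derivatives. Put
\[\Theta(\psi)=\sin\psi-\kappa(1-\cos\psi)-\frac1{4\kappa}.\]

\begin{prop}\label{valley}
There is $c_0>0$ such that, with $a=e^{-T}$ and $\psi=T-z$,
\[
\partial_TF=c_0a^\kappa\bigl(\Theta(\psi)+o(1)\bigr),\qquad
\partial_zF=-c_0a^\kappa\bigl(\sin\psi+o(1)\bigr)
\]
as $T\to\infty$, uniformly in $z$.
\end{prop}
\begin{proof}
By symmetry $F=6\int_Sr_1^{-2}V_{123}(q_{T,z})\,d\sigma$. Put
\[s_1=r_1/r_3=e^{-\xi_{12}-\xi_{23}},\qquad s_2=r_2/r_3=e^{-\xi_{23}}.\]
The image of $d\sigma$ under $(s_1,s_2)$ is a constant multiple of
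\[s_1^6s_2^6\,(1+s_1^2+s_2^2)^{-21/2}ds_1ds_2,\]
and $r_1^{-2}=(1+s_1^2+s_2^2)/s_1^2$ on $S$. So the image of $r_1^{-2}d\sigma$ under $(\xi_{12},\xi_{23})$ is a constant multiple of
\[e^{-5\xi_{12}-12\xi_{23}}\,(1+s_1^2+s_2^2)^{-19/2}\,d\xi_{12}\,d\xi_{23}.\]
Substitute $\xi_{12}=\nu(T+y_1)$ and $\xi_{23}=\nu(T+y_2)$. By \eqref{H} and \eqref{add},
\[\Lambda(h_{13})=T+y_1+y_2+\vartheta,\qquad\vartheta=\tfrac12\log\bigl(1+e^{-2(T+y_1+y_2)}\bigr)>0.\]
Since $\kappa=L+17\nu$, we find that $F=c\,e^{-\kappa T}f$ for a constant $c>0$, where
\[
f=\int_{\R^2}\frac{e^{-\kappa_1y_1-\kappa_2y_2}}{(4\cosh y_1\cosh y_2)^\kappa}\,
R\,\bigl(A-\cos(\psi+y_1+y_2+\vartheta-\beta)\bigr)\,dy_1dy_2
\]
and $R=e^{-L\vartheta}(1+s_1^2+s_2^2)^{-19/2}$.

The first factor of the integrand is integrable, because $0<\kappa_1,\kappa_2<\kappa$. The functions $R$ and $\vartheta$ depend only on $(T,y_1,y_2)$. We have $0<R\le1$, and $\partial_TR$ and $\partial_T\vartheta$ are bounded. For fixed $(y_1,y_2)$, as $T\to\infty$,
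\[R\to1,\qquad\vartheta\to0,\qquad\partial_TR\to0,\qquad\partial_T\vartheta\to0.\]
By dominated convergence and \eqref{constants} we obtain, uniformly in $z$,
\begin{gather*}
f=b\Bigl(1+\frac1{4\kappa^2}-\cos\psi\Bigr)+o(1),\\
\partial_Tf=b\sin\psi+o(1),\qquad\partial_zf=-b\sin\psi+o(1).
\end{gather*}
Since $\partial_TF=ca^\kappa(\partial_Tf-\kappa f)$, the proposition holds with $c_0=cb$.
\end{proof}

\section{Estimates on the Cylinder}\label{cylinder}
In this section we solve \eqref{system} and compare the solutions with the maps $q_{T,z}$. Identify $\R^{21}\setminus\{0\}$ with $\R\times S$ by $t=-\log|x|$. Then \eqref{system} becomes
\begin{equation}\label{cyl}
\mathcal Lp=\sum_ir_i^{-2}\,\nabla W_i(p),\qquad\mathcal L=\partial_t^2-19\,\partial_t+\Delta_S,
\end{equation}
where $r_i$ now denotes the function on $S$. Let $\cH_0$ and $\cH_1$ be the Hilbert spaces of maps $\R\times S\to\R^6\times\R$ with the norms
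\begin{align*}
\|f\|_0^2&=\int_\R e^{-|t|}\int_Sw|f|^2\,d\sigma\,dt,\\
\|p\|_1^2&=\int_\R e^{-|t|}\int_S\bigl(|p|^2+|\partial_tp|^2+|\nabla_Sp|^2\bigr)\,d\sigma\,dt.
\end{align*}
By \eqref{hardyS}, $\|p\|_0\le C_1\|p\|_1$. Translation by $s$ in the variable $t$ has norm at most $e^{|s|/2}$ on $\cH_1$. Each $p\in\cH_1$ is a continuous curve $t\mapsto p(t)$ in $L^2(S)$, and
\begin{equation}\label{trace}
\sup_{0\le t\le1}\|p(t)\|_{L^2(S)}\le C\|p\|_1.
\end{equation}
Equations on the cylinder are understood in the weak sense.

\begin{lem}\label{linear}
For $f\in\cH_0$ and $c\in\R^6\times\R$ there is a unique $p\in\cH_1$ with $\mathcal Lp=wf$ and $\bar p(0)=c$. It satisfies
\[\|p\|_1\le C_0\bigl(|c|+\|f\|_0\bigr)\]
with an absolute constant $C_0$.
\end{lem}
\begin{proof}
In this proof all constants are absolute, and $\|\cdot\|$ is the norm of $L^2(\R,e^{-|t|}dt)$. On this space, convolution with a kernel $k$ has norm at most $\int|k(t)|e^{|t|/2}dt$.

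Expand $p$ and $wf$ in an orthonormal basis of spherical harmonics. Let $y(t)$ and $\phi(t)$ be their coefficients along a harmonic of degree $l$. The equation reads
\[y''-19y'-l(l+19)y=\phi.\]
Its homogeneous solutions are spanned by $e^{-lt}$ and $e^{(l+19)t}$. The only non-zero ones of finite norm are the constants, for $l=0$. This proves uniqueness.

For $l\ge1$ take $y=-(2l+19)^{-1}k_l*\phi$, where $k_l(t)=e^{-lt}$ for $t\ge0$ and $k_l(t)=e^{(l+19)t}$ for $t\le0$. The convolution bound, applied to $k_l$ and $k_l'$, gives
\[l\|y\|+\|y'\|\le Cl^{-1}\|\phi\|.\]
For $l=0$ take
\[y'(t)=-\int_t^\infty e^{19(t-s)}\phi(s)\,ds,\qquad y(t)=c+\int_0^ty'(s)\,ds.\]
Then $\|y'\|\le C\|\phi\|$. For $s$ between $0$ and $t$ we have $|t|=|s|+|t-s|$, so Young's inequality gives $\|y-c\|\le C\|y'\|$.

Finally, \eqref{hardyS} and duality give $\|wf(t)\|_{W^{-1,2}(S)}^2\le C\int_Sw|f(t)|^2d\sigma$. So the sum of $(1+l)^{-2}\|\phi\|^2$ over the basis is at most $C\|f\|_0^2$. Summing the squares of the estimates above proves existence and the bound.
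\end{proof}

We now fix
\[\delta=\min\Bigl\{\frac1{100},\,\frac1{2C_0C_1}\Bigr\}.\]

\begin{prop}\label{exist}
For each $(T,z)\in\R^2$ there is a unique solution $p_{T,z}\in\cH_1$ of \eqref{cyl} with $\bar p_{T,z}(0)=\bar q_{T,z}$. It is invariant under $O(7)^3$, and for every $t$ the six $h$-components of $\bar p_{T,z}(t)$ are equal. For $T\ge1$,
\begin{equation}\label{close}
\|p_{T,z}-q_{T,z}\|_1\le Ce^{-(L-1)T}.
\end{equation}
\end{prop}
\begin{proof}
Equation \eqref{cyl} has the form $\mathcal Lp=w\,\mathcal N(p)$, where
\[\mathcal N(p)=w^{-1}\sum_ir_i^{-2}\,\nabla W_i(p).\]
By \eqref{small}, $|\mathcal N(p)|\le\delta$ and $|\mathcal N(p)-\mathcal N(\tilde p)|\le\delta|p-\tilde p|$ pointwise. Send $p\in\cH_1$ to the solution given by Lemma~\ref{linear} for $f=\mathcal N(p)$ and $c=\bar q_{T,z}$. This map has Lipschitz constant at most $C_0C_1\delta\le1/2$, so it has a unique fixed point.

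The equation and the prescribed mean are preserved by $O(7)^3$. They are also preserved when a permutation of $\{1,2,3\}$ is applied simultaneously to $(x_1,x_2,x_3)$ and to the indices of $h$. By uniqueness $p_{T,z}$ has these symmetries. Permutations act transitively on the ordered pairs $(i,j)$, so the six means are equal.

Write $p=p_{T,z}$ and $q=q_{T,z}$. By \eqref{link},
\[\mathcal L(p-q)=w\bigl(\mathcal N(p)-\mathcal N(q)\bigr)+\epsilon\sum_ir_i^{-2}\,\nabla V_i(q),\]
and $p-q$ has mean zero at $t=0$. Lemma~\ref{linear} and \eqref{Vsmall} give
\[\|p-q\|_1\le\tfrac12\|p-q\|_1+Ce^{-(L-1)T},\]
which proves \eqref{close}.
\end{proof}

The error in \eqref{close} is much larger than the gradient of $F$, but its square is much smaller. We therefore correct the parameter $T$ so that only quadratic errors appear. Define
\[
\tau(T,z)=T+\frac1{G(T)}\int_S\bigl(p_{T,z}(0)-q_{T,z}\bigr)\cdot J_T\,d\sigma.
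\]
By the Cauchy--Schwarz inequality, \eqref{muG}, \eqref{trace} and \eqref{close},
\begin{equation}\label{tau}
|\tau(T,z)-T|\le Ce^{-(L-2)T}\qquad\text{for }T\ge1.
\end{equation}

\begin{prop}\label{step}
Let $T$ be sufficiently large, let $z\in\R$, and put $a=e^{-T}$. Then there is a unique pair $(T^+,z^+)$ such that
\[p_{T,z}(t+1)=p_{T^+,z^+}(t)\qquad\text{for all }t.\]
It satisfies $|T^+-T|\le Ca^{L-2}$. With $\tau=\tau(T,z)$ and $\tau^+=\tau(T^+,z^+)$ we have, uniformly in $z$,
\begin{align}
z^+-z&=-\frac\epsilon{19}\,\partial_zF(T,z)+O(a^{\kappa+1}),\label{zstep}\\
G(T)(\tau^+-\tau)&=-\frac\epsilon{19}\,\partial_TF(T,z)+O(a^{\kappa+1}).\label{Tstep}
\end{align}
\end{prop}
\begin{proof}
Write $p=p_{T,z}$, $q=q_{T,z}$, $v=p-q$ and $d=a^{L-1}$. Note that
\[d^2a^{-2}=a^{2L-4}=a^{\kappa+1}.\]
By \eqref{trace} and \eqref{close}, $|\bar p(1)-\bar q|\le Cd$. The six $h$-components of $\bar p(1)$ are equal. By \eqref{muG} we have $-\mu'\ge C^{-1}a$ on $[T-1,T+1]$, and $d=o(a)$. Hence $\bar p(1)=\bar q_{T^+,z^+}$ for a unique pair $(T^+,z^+)$, and $|T^+-T|\le Cd/a$. The translate $p(\,\cdot+1)$ lies in $\cH_1$ and solves \eqref{cyl}, so it equals $p_{T^+,z^+}$.

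Let $\partial$ stand for $\partial_T$ or $\partial_z$, and put $J=\partial q$ and $y(t)=\int_Sv(t)\cdot J\,d\sigma$. Test the equation for $v$ with $J$, and test \eqref{jacobi} with $v(t)$. Both tests are legitimate by \eqref{hardyS}. We get
\[
y''-19y'=\int_S\sum_ir_i^{-2}\bigl(\nabla W_i(q+v)-\nabla U_i(q)-D^2U_i(q)v\bigr)\cdot J\,d\sigma.
\]
Since $D^3W_i$ is bounded, the expression in parentheses equals
\[\epsilon\nabla V_i(q)+\epsilon D^2V_i(q)v+O(|v|^2).\]
The field $J$ is bounded, so \eqref{Vsmall} yields
\[
y''-19y'=\epsilon\,\partial F(T,z)+\mathcal E(t),\qquad|\mathcal E(t)|\le C\Bigl(d^2+\int_Sw|v(t)|^2d\sigma\Bigr).
\]
By \eqref{close}, $\int_\R e^{-|t|}|\mathcal E(t)|\,dt\le Cd^2$. It follows that
\[y'(t)=-\frac\epsilon{19}\,\partial F(T,z)-\int_t^\infty e^{19(t-s)}\mathcal E(s)\,ds.\]
Indeed, the two sides differ by a multiple of $e^{19t}$. That multiple is zero, because the right-hand side is $O(e^{|t|})$ and $y'\in L^2(\R,e^{-|t|}dt)$. Integrating over $[0,1]$ gives
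\begin{equation}\label{ystep}
y(1)-y(0)=-\frac\epsilon{19}\,\partial F(T,z)+O(d^2).
\end{equation}

For $\partial=\partial_z$ the left-hand side of \eqref{ystep} is $z^+-z$. This proves \eqref{zstep}.

For $\partial=\partial_T$ we have $y(0)=G(T)(\tau-T)$. Put $q^+=q_{T^+,z^+}$ and write $v(1)=(q^+-q)+(p(1)-q^+)$. The last component of $J_T$ vanishes and $\partial_TJ_T$ is bounded, so
\[\int_S(q^+-q)\cdot J_T\,d\sigma=G(T)(T^+-T)+O(d^2a^{-2}).\]
Apply \eqref{trace}, \eqref{close} and \eqref{tau} at $(T^+,z^+)$. They give $\|p(1)-q^+\|_{L^2(S)}\le Cd$ and $|\tau^+-T^+|\le Cd/a$. Moreover $|J_{T^+}-J_T|$ and $|G(T^+)-G(T)|$ are at most $Cd/a$. Hence
\begin{align*}
\int_S\bigl(p(1)-q^+\bigr)\cdot J_T\,d\sigma&=G(T^+)(\tau^+-T^+)+O(d^2a^{-1})\\
&=G(T)(\tau^+-T^+)+O(d^2a^{-2}).
\end{align*}
Altogether $y(1)-y(0)=G(T)(\tau^+-\tau)+O(a^{\kappa+1})$. With \eqref{ystep} this proves \eqref{Tstep}.
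\end{proof}

\section{Completion of the Proof}\label{completion}
It remains to iterate the map $(T,z)\mapsto(T^+,z^+)$. Put
\[\chi=\tau-z,\qquad\chi^+=\tau^+-z^+,\qquad\mathcal I=\Bigl[\frac1{8\kappa},\,\frac1\kappa\Bigr].\]
The condition $\chi\in\mathcal I$ describes the valley. We first show that it is preserved.

\begin{lem}\label{trap}
There is $T_*$ such that if $T\ge T_*$ and $\chi\in\mathcal I$, then
\[\chi^+\in\mathcal I,\qquad T^+\ge z^+,\qquad C^{-1}e^{-\kappa z}\le z^+-z\le Ce^{-\kappa z}.\]
\end{lem}
\begin{proof}
Put $c_1=\epsilon c_0/19$. By \eqref{tau}, $\chi=T-z+o(1)$ as $T\to\infty$. Propositions~\ref{valley} and~\ref{step} give
\begin{equation}\label{zmove}
z^+-z=c_1a^\kappa\bigl(\sin\chi+o(1)\bigr).
\end{equation}
By \eqref{muG}, $G(T)\to0$, so $z^+-z=o\bigl(a^\kappa/G(T)\bigr)$. The same two propositions therefore give
\begin{equation}\label{chimove}
\chi^+-\chi=-\frac{c_1a^\kappa}{G(T)}\bigl(\Theta(\chi)+o(1)\bigr).
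\end{equation}
Also $a^\kappa/G(T)\le Ca^{\kappa-2}\to0$.

At the end points of $\mathcal I$ we have
\[
\Theta\Bigl(\frac1{8\kappa}\Bigr)\le\frac1{8\kappa}-\frac1{4\kappa}<0,\qquad
\Theta\Bigl(\frac1\kappa\Bigr)\ge\frac1\kappa-\frac1{6\kappa^3}-\frac1{2\kappa}-\frac1{4\kappa}>0.
\]
Choose $\theta>0$, less than half the length of $\mathcal I$, so that $\Theta\le-\theta$ within distance $\theta$ of the left end point and $\Theta\ge\theta$ within distance $\theta$ of the right one. For large $T$, \eqref{chimove} shows that $|\chi^+-\chi|<\theta$. It also shows that $\chi^+>\chi$ if $\chi$ is within distance $\theta$ of the left end point, and that $\chi^+<\chi$ if $\chi$ is within distance $\theta$ of the right one. In every case $\chi^+\in\mathcal I$.

By \eqref{tau} it follows that $T^+-z^+=\chi^++o(1)>0$ for large $T$. Finally, $\sin\chi$ has a positive lower bound on $\mathcal I$, and $T-z$ is bounded. So \eqref{zmove} gives the bounds for $z^+-z$.
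\end{proof}

\begin{proof}[Proof of Theorem~\ref{refined}]
Choose $z_0\ge T_*$ and put $T_0=z_0+1/(2\kappa)$. By \eqref{tau}, if $z_0$ is large enough then $\tau(T_0,z_0)-z_0\in\mathcal I$. Define
\[(T_{m+1},z_{m+1})=(T_m^+,z_m^+).\]
By induction Lemma~\ref{trap} applies at every step, because it gives $T_{m+1}\ge z_{m+1}>z_0\ge T_*$. Thus
\[C^{-1}e^{-\kappa z_m}\le z_{m+1}-z_m\le Ce^{-\kappa z_m}\qquad\text{for all }m.\]
Consequently $e^{\kappa z_{m+1}}-e^{\kappa z_m}$ lies between two positive constants. This proves (b), and it shows that $T_m\to\infty$.

Let $p=p_{T_0,z_0}$, regarded as a map on $\R^{21}\setminus\{0\}$. For every $f\in\cH_1$ and every ball $B_\rho$ centred at the origin,
\begin{equation}\label{back}
\begin{split}
\int_{B_\rho}\Bigl(|\nabla f|^2+\frac{|f|^2}{|x|^2}\Bigr)dx
&=|S^{20}|\int_{-\log\rho}^\infty e^{-19t}\int_S\bigl(|\partial_tf|^2+|\nabla_Sf|^2+|f|^2\bigr)d\sigma\,dt\\
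&\le C(\rho)\|f\|_1^2.
\end{split}
\end{equation}
A point has zero capacity, so $p\in W^{1,2}_\loc(\R^{21})$. By \eqref{hardy}, both sides of \eqref{system} are continuous functionals on $W^{1,2}_0(B_\rho)$. They agree on the test functions which vanish near $0$, and these are dense. So $p$ solves \eqref{system} weakly on $\R^{21}$. By Propositions~\ref{exist} and~\ref{min}, the map $u=(p,\omega_1,\omega_2,\omega_3)$ is energy minimizing. This proves (a).

The magnification $x\mapsto p(e^{-t}x)$ corresponds on the cylinder to translation by $t$. By construction $p(\,\cdot+m)=p_{T_m,z_m}$. For $m\le t\le m+1$ we therefore have
\[
\|p(\,\cdot+t)-(0,z_m)\|_1\le e^{1/2}\|p_{T_m,z_m}-q_{T_m,z_m}\|_1+\|q_{T_m,z_m}-(0,z_m)\|_1.
\]
The right-hand side tends to $0$ by \eqref{close} and Proposition~\ref{family}. The maps $\omega_i$ are unchanged by magnification, so \eqref{back} gives (c).
\end{proof}

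\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{analytic} we can choose $\nu$ and $\epsilon>0$ satisfying \eqref{small}. The metric \eqref{metric} is then complete and real analytic. Let $u$ be the map given by Theorem~\ref{refined}.

By (c) and the compactness of the circle, every sequence of magnifications of $u$ with $\rho\to0$ has a subsequence which converges strongly in $W^{1,2}_\loc$ to one of the maps \eqref{phi}. By (b), $z_m\to\infty$ and $z_{m+1}-z_m\to0$. So every $z\in\R/2\pi\Z$ is the limit of a subsequence of $(z_m)$ modulo $2\pi$, and along that subsequence $u(e^{-m}\,\cdot\,)\to\varphi_z$. This proves the theorem for $n=21$.

For $n>21$, extend $u$ to be independent of $x'$. Almost every slice $x'=\text{const}$ of a competitor is a competitor for $u$, so the extension is energy minimizing by Fubini's theorem. Its tangent maps at $0$ are again exactly the maps \eqref{phi}.
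\end{proof}

\end{document}
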